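\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cP}{{\cal P}}
\newcommand{\sd}{\,\triangle\,}
\newcommand{\pf}{\noindent{\bf Proof:} }
\begin{document}

\title{\bf Droplet nucleation for the Kawasaki dynamics at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the lifetime of a weakly supersaturated vapor in the Ising lattice gas on a large torus under Kawasaki dynamics, in every dimension $d\ge2$ and at every fixed subcritical temperature. The exponent is the one predicted by classical nucleation theory, the nucleation time is asymptotically exponential, and the vapor decays through a single critical Wulff droplet.
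\end{abstract}

\centerline{Mathematics Subject Classification Numbers: 60K35, 82C20, 82C26}

\section{Introduction}

\subsection{The nucleation problem}

Let $\Omega=(\Z/L\Z)^d$ with $d\ge 2$. For $\sigma\in\{0,1\}^\Omega$, let $|\sigma|$ be the number of particles, and let $H(\sigma)$ be the number of nearest neighbor pairs $xy$ with $\sigma_x\ne\sigma_y$. Let $\mu$ be the probability measure proportional to $e^{-\beta H}$.

In the {\em Kawasaki dynamics} $\sigma(t)$, the occupation numbers of each nearest neighbor pair $xy$ are exchanged at a rate $c_{xy}(\sigma)$, giving a configuration $\sigma^{xy}$. We assume only that the rates satisfy detailed balance for $\mu$ and lie between two fixed positive constants.

The inverse temperature $\beta>\beta_c(d)$ is fixed throughout. On $\Z^d$ there are then a vapor and a liquid phase, with densities
$$\rho_\pm=(1\pm m)/2\ ,$$
where $m>0$ is the spontaneous magnetization. We put slightly too many particles on the torus for a vapor in equilibrium, namely
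$$n=(\rho_-+\delta)L^d\ ,$$
and let the supersaturation $\delta$ decrease to zero. The natural units of length and of free energy are
$$R=1/\delta\qquad{\rm and}\qquad N=R^{d-1}\ .$$

To detect the liquid, let $\ell=\lfloor R^{1/(3d)}\rfloor$, divide $\Z/L\Z$ into intervals of length $\ell$ or $\ell+1$, and call the products of these intervals {\em blocks}. Let $\cL(\sigma)$ be the union of the blocks that are more than half full, and put
$$V(\sigma)=|\cL(\sigma)|/R^d\ .$$
Following Penrose and Lebowitz \cite{PL}, we describe the supersaturated vapor by a restricted ensemble,
$$\nu=\mu(\ \cdot\ |\ |\sigma|=n,\ V=0)\ .$$
The problem is to find how long the dynamics started from $\nu$ remains a vapor.

For the Glauber dynamics, which does not conserve particles, the corresponding problem was solved in the plane by Schonmann and Shlosman \cite{SS}, at any fixed subcritical temperature and in a vanishing field. See \cite{BGW} for upper bounds in higher dimension. These works rely on the attractiveness of the dynamics, which the Kawasaki dynamics lacks.

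For conservative dynamics there is an extensive theory in the limit $\beta\to\infty$, where the critical droplet has a bounded number of particles and the vapor is nearly ideal; see \cite{HOS,HNOS,BHS,BG} and the book \cite{BH}. The limit $\delta\to0$ was analyzed by Penrose \cite{Pe} for the Becker--D\"oring equations. We know of no earlier determination of the lifetime for the lattice gas itself at fixed temperature, in any dimension.

\subsection{The fractional droplets}

Let $\chi=\sum_x{\rm Cov}(\sigma_0,\sigma_x)$ be the compressibility of the vapor phase on $\Z^d$. For a set $E\subset{\mathbb R}^d$ of finite perimeter, let $\cP(E)$ be the integral of the surface tension over its reduced boundary. Put $\alpha=1-1/d$. The minimum of $\cP$ at volume $v$ is $wv^\alpha$ for a constant $w>0$, and it is attained by the Wulff shape. We write $W_v$ for the Wulff shape of volume $vR^d$ centered at the origin, and identify sets of sites with unions of unit cubes.

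The droplet $W_v$ takes up $mvR^d$ of the $\delta L^d$ excess particles. Leaving the others in the vapor should cost $(\delta L^d-mvR^d)^2/(2\chi L^d)$. If $R^{d+1}/L^d\to s$, the free energy relative to the pure vapor should therefore be $N\Phi(v)$, where
\begin{equation}\label{Phi}
\Phi(v)=wv^{\alpha}-\frac m\chi\, v+\frac{sm^2}{2\chi}\,v^2\ .
\end{equation}
When $s>0$, the fraction of the excess that lies in the droplet is $\eta=smv$, and $\Phi$ is a positive multiple of
$$\eta^\alpha+D(1-\eta)^2-D\ ,\qquad D=\frac{m^\alpha s^{-1/d}}{2\chi w}\ .$$

This function was introduced by Biskup, Chayes and Koteck\'y \cite{BCK}, who proved that its minimum governs the equilibrium of the planar Ising model \cite{BCKb}. Carlen, Carvalho, Esposito, Lebowitz and Marra \cite{CCELM} proved the same for the Cahn--Hilliard functional. One of their bounds comes from a family of fractional droplets interpolating between the uniform state and a full drop. The other comes from cutting the torus into a drop, an interface and a bulk, and estimating the last two separately. For that functional, the energy barrier was identified in \cite{GW}.

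By the computation in \cite{BCK}, $\Phi$ takes negative values exactly when $D$ exceeds $D_\star=\frac1d\left(\frac{d+1}2\right)^{(d+1)/d}$. This means that
$$s<s_\star=m^{d-1}(2\chi wD_\star)^{-d}\ ,$$
and this is the range in which the vapor is metastable. Since $\Phi'$ is convex, $\Phi$ then increases up to a {\em critical volume} $v_\star$, and decreases from there through its first positive zero $v_0$. The height of the barrier is
$$\Gamma=\Phi(v_\star)\ .$$
The case $s=0$ is that of classical nucleation theory, in which the droplet does not deplete the vapor. There
$$v_0=\left(\frac{w\chi}m\right)^d\ ,\qquad v_\star=\alpha^dv_0\ ,\qquad \Gamma=\frac{w^d}d\left(\frac{(d-1)\chi}{dm}\right)^{d-1}\ .$$

\subsection{The lifetime of the vapor}

We consider any sequence of pairs $(L,n)$ along which
\begin{equation}\label{regime}
R\to\infty\ ,\qquad R^{d+1}/L^d\to s\in[0,s_\star)\ ,\qquad \log L\le R^{1/(13d)}\ .
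\end{equation}
Thus the volume may be anywhere from the condensation threshold up to a stretched exponential in $1/\delta$. Let ${\mathbb P}_\nu$ be the law of the dynamics started from $\nu$. The first result says that the lifetime is $\exp\{(\Gamma+o(1))\delta^{1-d}\}$.

\begin{thm}\label{life} Let $d\ge2$ and $\beta>\beta_c(d)$, and assume (\ref{regime}). For every $\epsilon>0$ there is a $c>0$ such that, for all $R$ sufficiently large,
\begin{align}
{\mathbb P}_\nu\big(V(\sigma(t))\le\epsilon\big)&\ge1-e^{-cN}&&\hbox{for every }\ t\le e^{(\Gamma-\epsilon)N}\ ,\label{before}\\
{\mathbb P}_\nu\big(V(\sigma(t))\ge v_0-\epsilon\big)&\ge1-e^{-cN}&&\hbox{for every }\ t\ge e^{(\Gamma+\epsilon)N}\ .\label{after}
\end{align}
\end{thm}

The second result describes the transition. Fix a supercritical volume $v_1\in(v_\star,v_0)$, and define the {\em nucleation time}
$$\tau=\inf\{t\ :\ V(\sigma(t))\ge v_1\}\ .$$
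Say that $\sigma$ is {\em $\epsilon$--close to $W_v$} if $|\cL(\sigma)\sd(x+W_v)|\le\epsilon R^d$ for some $x$.

\begin{thm}\label{gate} Under the same hypotheses:

\noindent{\rm (a)} There are numbers $t_R=e^{(\Gamma+o(1))N}$ such that $\tau/t_R$ converges in law to an exponential variable of mean one.

\noindent{\rm (b)} For every $\epsilon>0$ there is an $\epsilon'>0$ such that, with probability tending to one, $\sigma(t)$ is $\epsilon$--close to $W_{v_\star}$ at all times $t\le\tau$ at which $|V(\sigma(t))-v_\star|\le\epsilon'$.
\end{thm}

We do not treat the prefactor of $t_R$, the growth of the droplet beyond $v_0$, or volumes larger than those in (\ref{regime}).

The proof uses the interpolating family of \cite{CCELM} as a route for the dynamics. In Sections 2 and 3 we show, by a microscopic form of their partition, that a fractional droplet has weight $e^{-(\Phi(v)+o(1))N}$ relative to the vapor. This gives the lower bound on the lifetime.

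For the upper bound we must pass from one fractional droplet to the next. The extra particles have to be collected from the whole torus, with the particle number conserved at each step, at a cost that is a small multiple of $N$. Section 4 does this with canonical paths in the sense of Jerrum and Sinclair \cite{JS}. The paths are built from the two--replica clusters of Chayes, Machta and Redner \cite{CMR}. The conservation law is met by the mountain climbing lemma, which was used for a similar purpose for matchings in \cite{BRVV}. Theorems \ref{life} and \ref{gate} are proved in Section 5.

\section{A local description of the two phases}

Distances and diameters are in the supremum norm. The box of radius $k$ about $x$ is $\Lambda_k(x)$, with radii rounded to integers. The letters $c,C$ denote positive constants independent of $R$, and all statements are for $R$ large. A quantity is {\em negligible} if it is eventually smaller than $e^{-MN}$ for every $M$. Note that $L^C=e^{o(N)}$ and $L/R\to\infty$.

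\subsection{Known equilibrium results}

Let $\phi$ be the random cluster measure on $\Z^d$ with $q=2$ and $p=1-e^{-\beta}$. Its infinite cluster has density $m$. Let $\phi_B^0$ and $\phi^1_B$ be the free and wired measures on a box $B$. We use four facts, valid for all $d\ge2$ and $\beta>\beta_c$.

\medskip
\noindent{\bf (F1)} For every event $A$ depending on the edges of $\Lambda_k$, and for $i=0,1$,
$$|\phi^i_{\Lambda_{3k}}(A)-\phi(A)|\le Ce^{-ck}\phi(A)\ .$$
In the vapor phase, $0\le{\rm Cov}(\sigma_x,\sigma_y)\le Ce^{-c|x-y|}$. For $d\ge3$ these are Corollary 1.4 and Theorem 1.1 of \cite{DGR}. For $d=2$ they follow from duality and \cite{Al}.

\medskip
\noindent{\bf (F2)} With $\phi$--probability at least $1-Ce^{-ck}$, the restriction of the configuration to $\Lambda_{4k}$ has exactly one cluster of diameter at least $k$, and this cluster meets $\Lambda_k$. The probability that the cluster of the origin is finite with diameter at least $k$ is at most $Ce^{-ck}$. See \cite{Pi,Bo2} for $d\ge3$; for $d=2$ this again follows from duality.

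\medskip
\noindent{\bf (F3)} Let $B$ be the centered box of radius $KR+O(1)$, and let $\sigma^B$ have the Gibbs distribution on $B$ with empty boundary. After rescaling by $R$, regard $\sigma^B$ as a function on $[-K,K]^d$, and let ${\rm dist}$ be a metric for weak convergence of functions with values in $[0,1]$. If $E$ has finite perimeter and is compactly contained in $(-K,K)^d$, then the upper and lower limits of
$$N^{-1}\log P\big({\rm dist}(\sigma^B,\rho_-+m1_E)\le\epsilon\big)$$
as $R\to\infty$ both tend to $-\cP(E)$ as $\epsilon\to0$. This is the surface order large deviation principle of \cite{Bo1,CP}. Its restrictions on the temperature were removed in \cite{Bo2,Bo3}. See \cite{BIV,BM} for accounts that include $d=2$. We need the lower bound only for Wulff shapes.

\medskip
\noindent{\bf (F4)} If $|E\sd W|\ge\epsilon|E|$ for every Wulff shape $W$ of volume $|E|$, then $\cP(E)\ge(1+c\epsilon^2)w|E|^\alpha$ \cite{FMP}.

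\subsection{Independent variables}

We use coupling from the past as in \cite{HS}. Give each edge an independent Poisson process of update times in $(-\infty,0]$, with uniform marks, and use these to run the random cluster heat bath dynamics from time $-\infty$. On the torus this gives a sample $\omega$ of the random cluster measure. On a box $B$ it gives samples $\omega_B^0$, $\omega_B^1$ of $\phi^0_B$, $\phi^1_B$ that depend only on the variables in $B$. By monotonicity, on $B$,
\begin{equation}\label{sandwich}
\omega^0_B\le\omega\le\omega_B^1\qquad{\rm and}\qquad\omega^0_B\le\omega^i_{B'}\le\omega_B^1\quad(B\subset B',\ i=0,1)\ .
\end{equation}

Give each site an independent uniform label and two independent fair bits. A cluster of diameter less than $\ell$ is occupied or empty according to the first bit of its site of smallest label. A larger cluster uses the second bit instead. By the Edwards--Sokal coupling, this turns $\omega$ into a sample $\sigma$ of $\mu$. If the clusters touching $\partial B$ are left empty, it turns $\omega_B^1$ into the field $\sigma^B$ of (F3). We write $P$ for the product law of all these variables. The same construction on $\Z^d$, with the infinite cluster left empty, gives the vapor phase.

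Call a site $x$ {\em $k$--regular} if $\omega^0_{\Lambda_{12k}(x)}$ and $\omega^1_{\Lambda_{12k}(x)}$ agree on $\Lambda_{4k}(x)$, and their common restriction has exactly one cluster of diameter at least $k$, which meets $\Lambda_k(x)$. We call it the {\em main cluster} of $x$. By (F1), (F2) and (\ref{sandwich}), a site is $k$--regular with probability at least $1-Ce^{-ck}$.

The main cluster of $x$ contains a connected set of diameter at least $k$ inside $\Lambda_{2k}(x)$. Hence the main clusters of two $k$--regular sites at distance at most $2k$ intersect.

\subsection{A partition of $\Omega$}

Let $x_Q$ be the lowest corner of the block $Q$, and call $\Lambda_{20\ell}(x_Q)$ the {\em range} of $Q$. For $y\in Q$, consider the cluster of $y$ in $\omega^0_{\Lambda_{12\ell}(x_Q)}$. If its diameter is at least $\ell$, put $\lambda_y=1$ and $\gamma_y=0$. Otherwise put $\lambda_y=0$, and let $\gamma_y$ be the first bit of its site of smallest label. Let $\iota_y$ be the indicator that this cluster is $\{y\}$. Let $\bar\gamma_y=1/2$ if $\iota_y=1$, and $\bar\gamma_y=\gamma_y$ otherwise. Thus $\gamma$ is a local version of the vapor, and $\gamma+\lambda$ of the liquid.

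Fix a large constant $k_0$. Call $Q$ {\em solid} if $\Lambda_{2\ell}(x_Q)$ contains a connected set of $k_0$--regular sites that fills at least three quarters of it. Call $Q$ {\em good} if

\smallskip
\noindent(i) $Q$ is solid and $x_Q$ is $\ell$--regular;

\noindent(ii) the averages of $\lambda$, $\iota$ and $\bar\gamma$ over $Q$ are within $\ell^{-1/4}$ of $m$, $\phi(0\hbox{ is isolated})$ and $\rho_-$ respectively;

\noindent(iii) the average of $\gamma-\bar\gamma$ over $Q$ is within $\ell^{-1/4}$ of zero.

\smallskip
\noindent Otherwise $Q$ is {\em bad}. These events depend only on the variables in the range of $Q$, and they do not involve the second bits.

\begin{lm}\label{blocks} If $k_0$ is large enough, then
$$P(Q\hbox{ is not solid})\le e^{-c\ell^{d-1}}\qquad\hbox{and}\qquad P(Q\hbox{ is bad})\le e^{-c\sqrt\ell}\ .$$
\end{lm}

\pf Tile space with cubes of side $k_0$, and call a cube open if all its sites are $k_0$--regular. The range of dependence, measured in cubes, is bounded, and the density of open cubes tends to one with $k_0$. By \cite{LSS}, the open cubes dominate a Bernoulli percolation of density as close to one as we like. For such a percolation, a box of side $j$ contains a cluster filling nine tenths of it, except with probability $e^{-cj^{d-1}}$ \cite[Theorem 1.1]{DP}. This proves the first bound, and the bound for (i) follows.

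Now use the construction on $\Z^d$. By (F1) and (F2), each of $\lambda_y,\iota_y,\gamma_y,\bar\gamma_y$ equals its infinite volume counterpart except with probability $Ce^{-c\ell}$. In the same way, that counterpart equals a function of the variables within distance $C\sqrt\ell$ of $y$ except with probability $Ce^{-c\sqrt\ell}$. Divide $Q$ into $O(\ell^{d/2})$ classes, each of size at least $c\ell^{d/2}\ge c\ell$, within which these functions are independent. By Hoeffding's inequality, the average over a class deviates from its mean by $\ell^{-1/4}/2$ with probability at most $e^{-c\sqrt\ell}$. \qed

\medskip
The main clusters of the sites that make $Q$ solid lie in one cluster of $\omega$, which we call {\em the cluster of $Q$}. Two solid blocks that share a face have the same cluster, because their boxes $\Lambda_{2\ell}$ overlap in more than half their volume.

If $Q$ is good, its cluster contains the main cluster of $x_Q$ at scale $\ell$. It therefore meets $Q$ exactly in $\{\lambda=1\}$, and good blocks that touch, even at a corner, have the same cluster. On a good block,
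\begin{equation}\label{local}
\sigma=\gamma\ \hbox{ if its cluster is empty}\ ,\qquad\sigma=\gamma+\lambda\ \hbox{ if its cluster is occupied}\ .
\end{equation}
The density is then within $3\ell^{-1/4}$ of $\rho_-$ or of $\rho_+$, respectively. The same holds for $\omega^1_B$ and $\sigma^B$ if the range of $Q$ lies in $B$. Such blocks are called {\em inner} for $B$.

The torus is thus divided into three parts: the union $S$ of the good liquid blocks, the union $G$ of the good vapor blocks, and the bad blocks. Let $b$ be the number of bad blocks, and let $X=\sum_y\gamma_y$. By (\ref{local}),
\begin{equation}\label{mass}
\big|\,|\sigma|-X-mVR^d\,\big|\le\ell^{-1/4}VR^d+C\ell^db\ .
\end{equation}

Call $(S,G)$ the {\em pattern}, and put $J=\lfloor\ell^{-1/4}N\rfloor$. When $b\le J$, the bad blocks have volume $o(R^d)$, and the good blocks form at most $2dJ+1$ components. Since $J\log L=o(N)$ by (\ref{regime}), there are only $e^{o(N)}$ patterns with $b\le J$.

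\subsection{The bulk contribution}

For a union of blocks $\cO$, let $X_\cO=\sum_{y\in\cO}\gamma_y$ and $\psi_\cO(h)=\log E\,e^{hX_\cO}$. Let $P_h^\cO$ be the measure with density $e^{hX_\cO-\psi_\cO(h)}$ with respect to $P$. We omit $\cO$ when it is all of $\Omega$. From now on $h=O(1/R)$, so that $h\ell^{2d}\to0$.

\begin{lm}\label{rare} For each block $Q$ let $F_Q$ be an event depending on its range, with $P(F_Q)\le e^{-a}$ and $a\ge c\sqrt\ell$. Then for all $j\ge1$,
$$P_h^\cO(\hbox{at least $j$ of the events $F_Q$ occur})\le e^{-c'aj}\ .$$
In particular, $E_h^\cO[e^b;\,b>J]$ is negligible.
\end{lm}

\pf Among any $j$ blocks we can choose at least $c''j$ with disjoint ranges. The terms of $hX_\cO$ that depend on these ranges have total size at most $C|h|\ell^dj\le j$. So the chosen events all occur with probability at most $e^{2j-c''aj}$. There are at most $L^{dj}$ sets of $j$ blocks, and $\log L=o(a)$. The last assertion follows from Lemma \ref{blocks} and $\sqrt\ell J/N\to\infty$. \qed

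\begin{lm}\label{bulk} Let $B$ be a union of a bounded number of boxes of side $O(R)$, possibly empty. Let $\cO$ be the union of the blocks whose range misses $B$, and let $n_B=\rho_-|\Omega\setminus\cO|$. Then
\begin{equation}\label{derivs}
\psi_\cO'(0)=\rho_-|\cO|+o(1)\ ,\qquad\psi_\cO''(h)=(\chi+o(1))L^d\ ,
\end{equation}
\begin{equation}\label{compare}
\psi(h)=\psi_\cO(h)+hn_B+o(N)\ ,\qquad \frac{{\rm d}P_h}{{\rm d}P_h^\cO}=e^{o(N)}\ \hbox{ on }\{b\le J\}\ .
\end{equation}
\end{lm}

\pf The variables $\gamma_y$ and $\gamma_{y'}$ are independent when $|y-y'|>C\ell$. At shorter distances, their means and covariance are those of the vapor phase up to $Ce^{-c\ell}$. Since $|\Omega\setminus\cO|=o(L^d)$, (F1) gives (\ref{derivs}) at $h=0$.

Consider a sum of $M$ variables bounded by $A$, with a dependency graph of maximal degree $D$. By \cite[Chapter 9]{FMN}, its $r$th cumulant is at most $2^{r-1}r^{r-2}M(D+1)^{r-1}A^r$ in absolute value. Apply this to the block sums of $\gamma$, for which $M\le(L/\ell)^d$, $A\le C\ell^d$ and $D\le C$. Summing the cumulant series gives
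$$|\psi''_\cO(h)-\psi''_\cO(0)|\le C|h|\ell^{2d}L^d=o(L^d)\ .$$

Next,
$$\frac{{\rm d}P_h}{{\rm d}P^\cO_h}=e^{h(X-X_\cO-n_B)}\,e^{\psi_\cO(h)+hn_B-\psi(h)}\ .$$
On $\{b\le J\}$ we have $X-X_\cO-n_B=o(R^d)$, so the first factor is $e^{o(N)}$. By Lemma \ref{rare}, both measures give this event probability at least $1/2$. Hence the second factor, a constant, is also $e^{o(N)}$. \qed

\medskip
Let $\psi^*(x)=\sup_h(hx-\psi(h))$, and put $Z=e^{-\psi^*(n)}$. By (\ref{derivs}), uniformly for bounded $u$, the supremum at $x=n-muR^d$ is attained at
$$h=\frac{1-smu+o(1)}{\chi R}\ .$$
This $h$ is the derivative of $\psi^*$ at $x$. Integrating in $u$, we obtain
\begin{equation}\label{legendre}
e^{-\psi^*(n-mvR^d)}=Z\exp\{-(\Phi(v)-wv^\alpha+o(1))N\}\ .
\end{equation}
When $s=0$, $|\log Z|$ is much larger than $N$. We never need its value, since it cancels from all ratios.

\section{The weight of a droplet}

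Let $\pi$ be the restriction of $\mu$ to $\{|\sigma|=n\}$, normalized so that $\pi(V=0)=1$. It is a reversible measure for the dynamics, and $\nu$ is its restriction to $\{V=0\}$.

\begin{thm}\label{static} {\rm (a)} For all $v\ge0$ and $\kappa>0$,
$$\pi\big(|\cL\sd W_v|\le\kappa R^d\big)\ge e^{-(\Phi(v)+o(1))N}\ .$$
{\rm (b)} For every compact interval $I\subset[0,\infty)$,
$$\pi(V\in I)\le e^{-(\min_I\Phi-o(1))N}\ .$$
{\rm (c)} For every $\epsilon>0$ there are $\epsilon',c>0$ such that
$$\pi\big(|V-v_\star|\le\epsilon',\ \sigma\hbox{ is not $\epsilon$--close to }W_{v_\star}\big)\le e^{-(\Gamma+c)N}\ .$$
\end{thm}

\subsection{The lower bound}

\begin{lm}\label{lower} For all $v\ge0$ and $\kappa>0$,
$$\mu\big(|\sigma|=n,\ |\cL\sd W_v|\le\kappa R^d\big)\ge Ze^{-(\Phi(v)+o(1))N}\ .$$
For $v=0$ this also holds with $\kappa=0$.
\end{lm}

\pf {\em The droplet.} For $v>0$, let $B=\Lambda_{KR}$, with $K$ so large that $B$ contains $2W_v$. Let $A$ be the following event. At most $J$ inner blocks are bad, and there is a union $S'$ of good inner blocks such that $|S'\sd W_v|\le\epsilon_RR^d$ and, in $\omega_B^1$, the clusters of the blocks of $S'$ avoid $\partial B$ and differ from the clusters of all other good inner blocks.

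Suppose that $b\le J$ and that $\sigma^B$ is weakly close to the profile of $W_v$. Let $S'$ consist of the good inner blocks whose cluster is occupied in $\sigma^B$. Counting particles inside and outside $W_v$ with (\ref{local}) shows that $|S'\sd W_v|/R^d$ is small. Hence (F3) and Lemma \ref{rare} give, if $\epsilon_R\to0$ slowly enough,
$$P(A)\ge e^{-(wv^\alpha+o(1))N}\ .$$
For $v=0$, take $B$ and $S'$ empty, and let $A$ be the sure event.

{\em The background.} Take $\cO$ and $n_B$ as in Lemma \ref{bulk}. By (\ref{derivs}) there is an $h=O(1/R)$ with
$$\psi'_\cO(h)=n-n_B-mvR^d\ .$$
We work under $P_h^\cO$. The variables in $B$ keep their original law, and they are independent of the others.

Call the first bit of $y$ {\em free} if $y\in\cO$ and $\iota_y=1$, and let $I$ be the number of free bits. Suppose that all blocks of $\cO$ satisfy (i). Then each free bit is the occupation number of an isolated site of $\omega$, and it affects $X_\cO$ only through that site. Given all other variables, the free bits are thus independent, with mean $p_h=e^h/(1+e^h)$. The conditional mean of $X_\cO$ is
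$$Y=\sum_{y\in\cO}\bar\gamma_y+(p_h-1/2)I\ .$$

Let $A'$ be the event that all blocks of $\cO$ satisfy (i) and (ii), and that $|Y-\psi'_\cO(h)|\le CL^{d/2}$. By Lemma \ref{rare}, (\ref{derivs}) and Chebyshev's inequality, $P_h^\cO(A')\ge1/2$ if $C$ is large. This event is independent of $A$ and does not involve the free bits. On it, $I\ge cL^d$.

On $A\cap A'$, require that the clusters in $\omega$ of the blocks of $S'$ be occupied, and that those of the other good inner blocks and of the blocks of $\cO$ be empty. These requirements are compatible, because $\omega\le\omega_B^1$ on $B$. They prescribe at most $2dJ+2$ second bits, so they have conditional probability $e^{-o(N)}$. When they hold, $\sigma=\gamma$ on $\cO$. The number of particles outside $\cO$ is then $n_B+mvR^d+o(R^d)$, and it does not depend on the free bits.

{\em The constraint.} The condition $|\sigma|=n$ now prescribes the sum of the free bits. The prescribed value is $p_hI+u$ with $|u|\le CL^{d/2}+o(R^d)$. By Stirling's formula its probability is at least
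$$cI^{-1/2}e^{-Cu^2/I}=e^{-o(N)}\ ,$$
where we used $R^{2d}/L^d=O(N)$.

Given their sum, the free bits equal to one form a uniformly chosen subset of relative size $1/2+O(1/R)$. By Hoeffding's inequality for sampling without replacement, (iii) holds in all blocks of $\cO$ with conditional probability at least $1-L^de^{-c\sqrt\ell}$.

We have found an event of $P_h^\cO$--probability at least $e^{-(wv^\alpha+o(1))N}$ on which $|\sigma|=n$, $\cL\cap\cO=\emptyset$ and $|\cL\sd W_v|=o(R^d)$. On this event $X_\cO=n-n_B-mvR^d+o(R^d)$. So, by (\ref{compare}),
$$\frac{{\rm d}P}{{\rm d}P_h^\cO}=e^{\psi(h)-h(n-mvR^d)+o(N)}\ge e^{-\psi^*(n-mvR^d)-o(N)}\ .$$
Now use (\ref{legendre}). \qed

\subsection{The surface tension contribution}

\begin{lm}\label{surface} If $v_R\to v>0$, then
$$P_h(V=v_R,\ b\le J)\le e^{-(wv^\alpha-o(1))N}\ .$$
If we also require that $\sigma$ not be $\epsilon$--close to $W_v$, then $wv^\alpha$ may be replaced by $wv^\alpha+c$, where $c=c(\epsilon,v)>0$.
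\end{lm}

\pf By Lemmas \ref{blocks} and \ref{rare}, we can fix $M$ so that, outside an event of probability $e^{-(wv^\alpha+1)N}$, at most $M(R/\ell)^{d-1}$ blocks are not solid. Let $\hat S$ be the union of the solid blocks whose cluster is occupied. Every face of its boundary belongs to a block that is not solid. Therefore $\hat S$ has perimeter at most $CMN$. Moreover, $\hat S$, $S$ and $\cL$ differ by sets of volume $o(R^d)$.

There are $e^{o(N)}$ patterns. It thus suffices to bound the probability of one pattern $(S,G)$ for each $R$, chosen among those compatible with the conditions imposed so far. Fix a corresponding set $\hat S$. These sets are now deterministic, and we may pass to subsequences.

{\em Localization.} Fix a small $\kappa>0$, and divide $\Omega$ into boxes with sides between $R$ and $2R$. By the relative isoperimetric inequality, the boxes in which $\hat S$ has volume less than $\kappa R^d$ together contain at most $CM\kappa^{1/d}R^d$ of its volume.

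At most $(v+1)/\kappa$ boxes remain. Cover them by boxes $\Lambda_{KR}(z_i)$, $1\le i\le r$, such that the $\Lambda_{7KR}(z_i)$ are disjoint. To do so, start with $K=1/\kappa$, and whenever two of the enlarged boxes meet, drop one center and multiply $K$ by $15$. Along a subsequence, $r$ and $K$ are constant.

The complement of $G$ has volume at most $(v+1)R^d$. By averaging over radii, there are boxes $B_i$, centered at $z_i$ and with radii between $KR$ and $2KR$, such that the numbers $a_i$ of boundary sites of $B_i$ outside $G$ satisfy
$$\sum_ia_i\le2(v+1)\kappa N\ .$$
Let $S_i$ be the union of the blocks of $S$ contained in $B_i$. By compactness of sets of bounded perimeter, we may assume that $(S_i-z_i)/R$ converges in $L^1$ to a set $E_i$ of finite perimeter. Then
\begin{equation}\label{volumes}
v-CM\kappa^{1/d}\le\sum_i|E_i|\le v\ .
\end{equation}

{\em Disconnection.} Let $D_i$ be the decreasing event that no open path in $B_i$ joins $S_i$ to $G$. The pattern forces $\omega\in D_i$. Indeed, blocks of $S$ and $G$ do not touch. Such a path would therefore have diameter at least $\ell$, and it would belong to the clusters of the blocks at both its ends.

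Let $B_i'$ be the box about $z_i$ of radius $3\lceil2KR\rceil$. By (\ref{sandwich}), the pattern also forces $\omega^0_{B_i'}\in D_i$. Applying (\ref{compare}) with $B=\bigcup_iB_i'$, and then (F1), we get
\begin{equation}\label{product}
P_h(\hbox{the pattern is }(S,G))\le e^{o(N)}\prod_i\phi^0_{B_i'}(D_i)\le e^{o(N)}\prod_i\phi^1_{B_i'}(D_i)\ .
\end{equation}

Let $D_i'$ be the event that $D_i$ holds and that all edges at the $a_i$ exceptional boundary sites are closed. By the FKG inequality,
$$\phi^1_{B_i'}(D_i)\le e^{2d\beta a_i}\phi^1_{B_i'}(D_i')\ .$$
On $D_i'$, the clusters that meet $S_i$ stay in $B_i$ and avoid $G$.

{\em Comparison with a droplet in a box.} Keep $S$ and $G$ fixed. Take a new sample from $P$ in which $\omega^1_{B_i'}\in D_i'$ and at most $J$ blocks are bad. Among the clusters of its good inner blocks, require that those meeting $S_i$ be occupied in $\sigma^{B_i'}$, and that the others be empty. This has conditional probability at least $2^{-2dJ-1}$.

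The good inner blocks of the new sample are then liquid if they lie in $S_i$, and vapor if they lie in $G$ or outside $B_i$. The rest of $B_i'$ has volume $o(R^d)$. So $\sigma^{B_i'}$ is at distance $o(1)$ from $\rho_-+m1_{E_i}$. By (F3) and Lemma \ref{rare},
$$\phi^1_{B'_i}(D_i')\le e^{-(\cP(E_i)-o(1))N}\ .$$

Let $E$ be a union of very distant translates of the $E_i$. The probability in (\ref{product}) is at most
$$\exp\{-(\cP(E)-4d\beta(v+1)\kappa-o(1))N\}\ .$$
Since $\cP(E)\ge w|E|^\alpha$, the first claim follows from (\ref{volumes}) on letting $\kappa\to0$.

For the second claim, suppose that $|E\sd W|\le\epsilon/2$ for a Wulff shape $W$ of volume $|E|$. Then $W$ meets at most one of the translates. By (\ref{volumes}), if $\kappa$ is small, every configuration with this pattern is $\epsilon$--close to $W_v$, which is excluded. Hence (F4) applies to $E$. It improves the bound by an amount that stays positive as $\kappa\to0$. \qed

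\subsection{The upper bound}

\noindent{\bf Proof of Theorem \ref{static}:} Let $v_R\to v\ge0$, and let $h$ attain the supremum defining $\psi^*(n-mvR^d)$. By (\ref{mass}) and (\ref{legendre}), on the event $\{|\sigma|=n,\ V=v_R\}$,
$$\frac{{\rm d}P}{{\rm d}P_h}=e^{\psi(h)-hX}\le Z\exp\{-(\Phi(v)-wv^\alpha-o(1))N+b\}\ .$$
Use Lemma \ref{rare} on $\{b>J\}$. On $\{b\le J\}$, use Lemma \ref{surface}, or the trivial bound if $v=0$. This gives
\begin{equation}\label{upper}
\mu(|\sigma|=n,\ V=v_R)\le Ze^{-(\Phi(v)-o(1))N}\ .
\end{equation}
If $v>0$, we gain a factor $e^{-c(\epsilon,v)N}$ by requiring that $\sigma$ not be $\epsilon$--close to $W_v$.

For $v=0$, (\ref{upper}) and Lemma \ref{lower} give
\begin{equation}\label{norm}
\mu(|\sigma|=n,\ V=0)=Ze^{o(N)}\ .
\end{equation}
Part (a) now follows from Lemma \ref{lower}.

The function $V$ takes at most $L^d+1$ values. Applying (\ref{upper}) to the heaviest value in $I$, along convergent subsequences, proves (b). If (c) failed with $c=c(\epsilon,v_\star)/2$ for every $\epsilon'$, we could find a subsequence and values $v_R\to v_\star$ contradicting the improved form of (\ref{upper}). \qed

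\section{The construction of good paths}

The Dirichlet form of the dynamics is
$$\cE(f)=\frac12\sum_\sigma\pi(\sigma)\sum_{xy}c_{xy}(\sigma)\big(f(\sigma^{xy})-f(\sigma)\big)^2\ .$$
The goal of this section is to show that there is no appreciable barrier between two ensembles whose liquid regions nearly coincide.

\begin{thm}\label{transport} Fix $v\ge0$ and $\kappa\in(0,1)$. Let $A$ and $A'$ be sets of configurations with $n$ particles such that, for all $\sigma\in A$ and $\sigma'\in A'$,
$$|V(\sigma)-v|\le\kappa\qquad\hbox{and}\qquad|\cL(\sigma)\sd\cL(\sigma')|\le\kappa R^d\ .$$
Then for all $f$ with values in $[0,1]$,
$$\sum_{\sigma\in A,\ \sigma'\in A'}\pi(\sigma)\pi(\sigma')\big(f(\sigma)-f(\sigma')\big)^2\le e^{C_0\kappa^\alpha N}\,\pi(|V-v|\le3\kappa)\,\cE(f)+r_R\ .$$
Here $C_0$ depends only on $d$ and $\beta$, and $r_R$ is negligible and independent of $f$.
\end{thm}

\subsection{Two replicas}

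We recall the representation of \cite{CMR}. Given $\sigma$ and $\sigma'$, let $\Delta$ be the set of sites where they differ. The {\em sign} of $x\in\Delta$ is $\sigma_x-\sigma'_x$. To {\em swap} a set of sites is to exchange the values of $\sigma$ and $\sigma'$ on it.

An edge with at most one end in $\Delta$ contributes to $H(\sigma)+H(\sigma')$ an amount that no swap changes. An edge inside $\Delta$ contributes $0$ if the signs at its ends agree, and $2$ if they do not. Open each edge inside $\Delta$ whose signs agree with probability $1-e^{-2\beta}$, independently, and let $\zeta$ be the set of open edges. The components of the graph $(\Delta,\zeta)$ are the {\em $\zeta$--clusters}.

In the weight of the triple $(\sigma,\sigma',\zeta)$, an edge inside $\Delta$ now carries the factor $1-e^{-2\beta}$ if it is open, and $e^{-2\beta}$ if it is closed. The signs enter only through the condition that they be constant on $\zeta$--clusters. This has two consequences.

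\smallskip
\noindent{\bf (S1)} Swapping a union of $\zeta$--clusters does not change the weight. Closing an open edge multiplies the weight by at least $e^{-2\beta}$.

\smallskip
\noindent{\bf (S2)} For two independent Gibbs samples in a box with empty boundary, the probability that $x$ and $y$ lie in one $\zeta$--cluster is
$$E[(\sigma_x-\sigma'_x)(\sigma_y-\sigma'_y)]=2\,{\rm Cov}(\sigma_x,\sigma_y)\ .$$

Let $\Pi$ be the measure on triples obtained from $\pi\otimes\pi$ by adding $\zeta$. We show next that the large $\zeta$--clusters are essentially confined to the region where the two replicas are in different phases.

\begin{lm}\label{tame} There is a family ${\mathfrak T}$ of $e^{o(N)}$ unions of blocks with the following property. Fix $\bar v$. Outside a set of negligible $\Pi$--measure, every triple with $V(\sigma),V(\sigma')\le\bar v$ admits a set $T\in{\mathfrak T}$ such that

\noindent{\rm (a)} $|T|\le|\cL(\sigma)\sd\cL(\sigma')|+o(R^d)$;

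\noindent{\rm (b)} every $\zeta$--cluster of diameter at least $\sqrt\ell$ lies in $T$;

\noindent{\rm (c)} on each block outside $T$, the densities of $\sigma$ and $\sigma'$ are within $3\ell^{-1/4}$ of the same one of the numbers $\rho_\pm$.
\end{lm}

\pf Construct $\sigma$ and $\sigma'$ from two independent copies of the variables of Section 2, and $\zeta$ from further independent uniform variables on the edges. The same uniform variables define open edges for the pair $(\gamma,\gamma')$, and for the pair $(\gamma+\lambda,\gamma'+\lambda')$. Call $Q$ {\em clean} if for neither pair is there an open path from a site $y\in Q$ to a site at distance at least $\sqrt\ell/2$ from $y$. This event depends only on the range of $Q$.

Near $Q$, the field $\gamma$ agrees with a sample of the vapor phase except with probability $e^{-c\ell}$. By (S2) in the infinite volume limit and (F1), the first pair has such a path with probability at most $e^{-c\sqrt\ell}$. The same holds for the second pair, since flipping all first bits turns $\gamma$ into $1-\gamma-\lambda$.

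Call a block {\em faulty} if it is bad in one of the copies or is not clean, and let $b^*$ be the number of faulty blocks. Let $h$ attain the supremum defining $\psi^*(n)$, and tilt both copies by $h$. The proof of Lemma \ref{rare} shows that $b^*\ge j$ has tilted probability at most $e^{-c\sqrt\ell j}$.

On $\{|\sigma|=n,\ V\le\bar v\}$, (\ref{mass}) gives ${\rm d}P/{\rm d}P_h\le Ze^{CN+b}$. By (\ref{norm}), the contribution of $\{b^*>J\}$ to the $\Pi$--measure of the triples considered is at most
$$e^{CN}\sum_{j>J}e^{2j-c\sqrt\ell j}\ ,$$
which is negligible.

When $b^*\le J$, let $T$ consist of the faulty blocks, the blocks touching them, and $\cL(\sigma)\sd\cL(\sigma')$. This set is determined by the faulty blocks and the two patterns, so it takes $e^{o(N)}$ values. Properties (a) and (c) are immediate.

Finally, let $Q$ be a block outside $T$. By (\ref{local}), on the union of $Q$ and the blocks touching it, $(\sigma,\sigma')$ equals one of the two pairs above. Since $Q$ is clean, no $\zeta$--cluster of diameter at least $\sqrt\ell$ meets $Q$. \qed

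\subsection{Three elementary lemmas}

The following facts are standard. We include their short proofs.

\begin{lm}\label{order} Any $T\subset\Omega$ with $|T|=o(L^d)$ can be ordered so that, for every initial segment, at most $C|T|^\alpha$ edges join the segment to the rest of $T$. Here $C$ depends only on $d$.
\end{lm}

\pf Let $k=\lceil|T|^{1/d}\rceil$, and divide $\Omega$ into boxes with sides between $k$ and $2k$. For some translate of this partition, at most $d|T|/k$ edges of $T$ join different boxes. List $T$ box by box, and lexicographically within each box. An initial segment splits at most one box, and it cuts at most $d(2k)^{d-1}$ edges there. \qed

\medskip
The next statement is the mountain climbing lemma.

\begin{lm}\label{climb} Suppose that $M$ signs $\pm1$ with sum zero are arranged on a circle. There is a sequence of at most $(M+1)^2$ arcs, starting with the empty arc and ending with the whole circle, such that each arc has sum zero and consecutive arcs differ in exactly two positions.
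\end{lm}

\pf Let $F(0),\dots,F(M)$ be the partial sums. Choose the starting point so that $F(0)=F(M)=0$ is their minimum, and let $F(k)$ be their maximum. Consider the graph whose vertices are the pairs $(i,j)\in[0,k]\times[k,M]$ with $F(i)=F(j)$. Two vertices are adjacent if both coordinates differ by one.

Let $u,u'$ be the numbers of neighbors of $i,j$, within their respective intervals, at which $F$ is higher. Let $e,e'$ be the numbers at which it is lower. The degree of $(i,j)$ is $uu'+ee'$. If both points are interior, then $u+e=u'+e'=2$ and the degree is even. If exactly one is an endpoint, the other is an interior point at the extreme height, and the degree is two.

So the only vertices of odd degree are $(0,M)$ and $(k,k)$, and they are joined by a simple path. Along this path take the arcs $\{j+1,\dots,M\}\cup\{1,\dots,i\}$. \qed

\begin{lm}\label{move} Let $g(\sigma)=\max_{x,y}(f(\sigma^{xy})-f(\sigma))^2$, where $x$ and $y$ range over all sites. Then $\sum_\sigma\pi(\sigma)g(\sigma)\le L^C\cE(f)$.
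\end{lm}

\pf Suppose $\sigma_x=1$ and $\sigma_y=0$, and take a shortest path from $x$ to $y$. Slide the last particle on the path to $y$, then slide the one before it to the site just vacated, and so on. This reaches $\sigma^{xy}$ in at most $dL$ nearest neighbor moves.

Each intermediate configuration differs from $\sigma$ in at most four sites. Its weight is therefore at least $e^{-8d\beta}\pi(\sigma)$, and it arises from at most $L^C$ triples $(\sigma,x,y)$. The Schwarz inequality and the lower bound on the rates finish the proof. \qed

\subsection{The proof of Theorem \ref{transport}}

Write the left side as a sum over triples with respect to $\Pi$. The triples excluded in Lemma \ref{tame} give the term $r_R$. For each of the others fix a set $T$ as in that lemma, so that $|T|\le(\kappa+o(1))R^d$. For each set in ${\mathfrak T}$ of at most this size, fix once and for all an order as in Lemma \ref{order}.

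{\em The path.} Call a $\zeta$--cluster {\em small} if its diameter is less than $\sqrt\ell$. Fix an order of the blocks, and assign each small cluster to the first block that it meets. List the sites of $\Delta$ as follows. First come the small clusters, block by block and one cluster at a time, with ties broken lexicographically. Then come all sites of the remaining clusters, in the order of $T$. This list depends only on $\Delta$, $\zeta$ and $T$. It does not depend on the signs.

Close the list into a circle. The signs sum to zero because $|\sigma|=|\sigma'|$. Swap $(\sigma,\sigma')$ on each of the arcs of Lemma \ref{climb}. Both members of every resulting pair have exactly $n$ particles. The first members form a path from $\sigma$ to $\sigma'$ in which each step moves one particle. Hence one of these pairs, $(\tilde\sigma,\tilde\sigma')$, satisfies
\begin{equation}\label{step}
\big(f(\sigma)-f(\sigma')\big)^2\le L^Cg(\tilde\sigma)\ .
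\end{equation}

{\em The liquid volume.} Let $Q$ be a block outside $T$. All $\zeta$--clusters meeting $Q$ are small. Except for at most two such blocks, the clusters assigned to $Q$ are either all swapped or all left alone. In that case $\tilde\sigma'$ agrees with $\sigma$ or with $\sigma'$ on the whole part of $Q$ at distance more than $\sqrt\ell$ from its boundary.

By Lemma \ref{tame}(c), it follows that $\cL(\tilde\sigma')$ and $\cL(\sigma)$ differ only in $T$ and in two further blocks. Therefore
\begin{equation}\label{stays}
|V(\tilde\sigma')-v|\le3\kappa\ .
\end{equation}

{\em The energy.} For a site $x$, let $\Xi(x)$ consist of the edges of $\Lambda_\ell(x)$ together with, if $x\in T$, the edges joining the initial segment of $T$ ending at $x$ to the rest of $T$. The arc cuts the list in at most two places, say after the sites $x$ and $y$. Every edge of $\zeta$ with exactly one end in the arc then belongs to $\Xi=\Xi(x)\cup\Xi(y)$. By Lemma \ref{order}, and since $\ell^d=o(N)$,
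$$|\Xi|\le C\kappa^\alpha N\ ,$$
with $C$ depending only on $d$.

The arc is a union of $(\zeta\setminus\Xi)$--clusters. So, by (S1),
\begin{equation}\label{weight}
\Pi(\sigma,\sigma',\zeta)\le e^{2\beta|\Xi|}\,\Pi(\tilde\sigma,\tilde\sigma',\zeta\setminus\Xi)\ .
\end{equation}

{\em The multiplicity.} We count the triples that lead to a given $(\tilde\sigma,\tilde\sigma',\zeta\setminus\Xi)$. The set $\Delta$ is known, since swaps preserve it. There are $e^{o(N)}$ choices of $T$, $x$ and $y$, and these determine $\Xi$. There are at most $2^{|\Xi|}$ choices of $\zeta\cap\Xi$, and then the list is known. There are at most $L^C$ choices of the arc, and swapping it back recovers $\sigma$ and $\sigma'$.

Combining this count with (\ref{step}), (\ref{stays}) and (\ref{weight}), the sum over the remaining triples is at most
$$e^{(C\kappa^\alpha+o(1))N}\,\pi(|V-v|\le3\kappa)\sum_{\tilde\sigma}\pi(\tilde\sigma)g(\tilde\sigma)\ ,$$
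with $C$ depending only on $d$ and $\beta$. Lemma \ref{move} completes the proof. \qed

\section{The decay of the vapor}

\subsection{The proof of Theorem \ref{life}}

We may assume that $\epsilon$ is small. Let $f_t(\sigma)={\mathbb P}_\sigma(V(\sigma(t))=0)$. By reversibility and the spectral theorem, the law of $\sigma(t)$ under ${\mathbb P}_\nu$ is $f_t\,\pi$, and
\begin{equation}\label{density}
0\le f_t\le1\ ,\qquad\sum_\sigma\pi(\sigma)f_t(\sigma)=1\ ,\qquad\cE(f_t)\le1/t\ .
\end{equation}
Since $\Phi>0$ on $(0,v_0)$, Theorem \ref{static}(b) gives, for each compact interval $I\subset(0,v_0)$,
\begin{equation}\label{gap}
\sup_t\,{\mathbb P}_\nu\big(V(\sigma(t))\in I\big)\le\pi(V\in I)\le e^{-cN}\ .
\end{equation}

Let $A$ be a set of configurations disjoint from $\{V=0\}$. By (\ref{density}) and detailed balance, the expected number of jumps into $A$ per unit time is at most $CL^d\pi(A)$. Thus
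\begin{equation}\label{flux}
{\mathbb P}_\nu\big(\sigma(u)\in A\hbox{ for some }u\le t\big)\le CL^d\,t\,\pi(A)\ .
\end{equation}

One move changes $V$ by $o(1)$. To exceed $v_\star$, the process must therefore enter a set on which $V=v_\star+o(1)$. By Theorem \ref{static}(b), this set has weight at most $e^{-(\Gamma-o(1))N}$. Hence
\begin{equation}\label{early}
{\mathbb P}_\nu\big(V(\sigma(u))>v_\star\hbox{ for some }u\le e^{(\Gamma-\epsilon)N}\big)\le e^{-\epsilon N/2}\ .
\end{equation}
Together with (\ref{gap}), this proves (\ref{before}).

To prove (\ref{after}), we follow the fractional droplets over the barrier. Fix $\bar v>v_0$ such that $\Phi<0$ on $(v_0,\bar v]$. Let $\kappa=\bar v/r$, where $r$ is a large integer, and put
$$A_j=\big\{\sigma\ :\ |\sigma|=n,\ |\cL(\sigma)\sd W_{j\kappa}|\le\kappa R^d\big\}\ ,\qquad0\le j\le r\ .$$
In particular $A_0=\{V\le\kappa\}$. Let $\|\cdot\|_j$ be the norm of $L^2(\pi(\,\cdot\,|A_j))$.

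Theorem \ref{transport} applies to $A_j$ and $A_{j+1}$, with $v=j\kappa$ and with $3\kappa$ in place of $\kappa$. The function $\Phi$ is continuous, and $\Phi\le\Gamma$ on $[0,\bar v]$. So by Theorem \ref{static}(a) and (b) we can fix $r$ so large that, for every $j<r$,
$$e^{C_0(3\kappa)^\alpha N}\,\frac{\pi(|V-j\kappa|\le9\kappa)}{\pi(A_j)\,\pi(A_{j+1})}\le e^{(\Gamma+\epsilon/2)N}\ .$$
The term $r_R$ remains negligible after division by $\pi(A_j)\pi(A_{j+1})$.

Let $t\ge e^{(\Gamma+\epsilon)N}$. By (\ref{density}) and the triangle inequality on $A_j\times A_{j+1}$,
$$\|f_t\|_j\le\|f_t\|_{j+1}+2e^{-\epsilon N/4}\ .$$
At the end of the chain, $\|f_t\|_r^2\le1/\pi(A_r)\le e^{-cN}$, because $\Phi(\bar v)<0$. Hence $\|f_t\|_0\le e^{-c'N}$. Since $\pi(A_0)\le e^{o(N)}$,
$${\mathbb P}_\nu\big(V(\sigma(t))\le\kappa\big)\le\pi(A_0)\|f_t\|_0\le e^{-c'N/2}\ .$$
Together with (\ref{gap}) for $I=[\kappa,v_0-\epsilon]$, this proves (\ref{after}). \qed

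\subsection{The proof of Theorem \ref{gate}}

By (\ref{early}) and (\ref{after}),
\begin{equation}\label{logtau}
N^{-1}\log\tau\to\Gamma\qquad\hbox{in probability}\ .
\end{equation}

For (b), let $A$ and $c$ be the set and the constant of Theorem \ref{static}(c), with $\epsilon'<v_\star$. By (\ref{flux}), the probability of entering $A$ before time $e^{(\Gamma+c/2)N}$ tends to zero. By (\ref{logtau}), $\tau$ occurs before that time with probability tending to one.

For (a), let $U=\{V<v_1\}$ and $\hat\pi=\pi(\,\cdot\,|U)$. By Theorem \ref{static}(b), $1\le\pi(U)\le e^{o(N)}$. Put
$$q_t(\sigma)={\mathbb P}_\sigma(\tau>t)\qquad{\rm and}\qquad u(t)=\hat\pi(q_t)\ .$$
The semigroup killed outside $U$ is self--adjoint, so that
$$\cE(q_t)\le\pi(U)/t\qquad{\rm and}\qquad u(t+t')=\hat\pi(q_tq_{t'})\ .$$

Apply Theorem \ref{transport} with $v=0$ and $A=A'=\{V\le\kappa/2\}$, where $\kappa$ is so small that $C_0\kappa^\alpha\le\Gamma/4$ and $3\kappa<v_1$. The rest of $U$ has weight at most $e^{-cN}$, by (\ref{gap}). It follows that
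$${\rm Var}_{\hat\pi}(q_t)\le e^{-c'N}\qquad\hbox{for all }t\ge e^{\Gamma N/2}\ .$$
Since $\nu\le e^{o(N)}\hat\pi$, we obtain, uniformly for $t,t'\ge e^{\Gamma N/2}$,
\begin{equation}\label{memory}
{\mathbb P}_\nu(\tau>t)=u(t)+o(1)\qquad{\rm and}\qquad u(t+t')=u(t)u(t')+o(1)\ .
\end{equation}

The function $u$ is continuous and decreases from one to zero. Choose $t_R$ with $u(t_R)=1/e$. By (\ref{logtau}) and the first relation in (\ref{memory}), $t_R=e^{(\Gamma+o(1))N}$. The second relation gives $u(xt_R)\to e^{-x}$ for every rational $x>0$, and then for every $x>0$ by monotonicity. Hence ${\mathbb P}_\nu(\tau>xt_R)\to e^{-x}$. \qed

\end{document}
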